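\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lb}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
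\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\onto}{\twoheadrightarrow}

\begin{document}
\title{Twisted Connes rigidity up to finite ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an ICC group with property (T) which is a subgroup of a finite product of hyperbolic groups, and let $\sigma$ be the restriction to $G$ of a twist of this product. We show that the factor $L_\sigma(G)$ has, up to unitary conjugacy, only finitely many decompositions as a twisted group algebra of an ICC group. In particular, only finitely many groups have the same von Neumann algebra as $G$. This answers Popa's finite-to-one question for all ICC hyperbolic groups with property (T). For these groups it also follows that the deformed algebra $C_r^*(G,\sigma)$ determines the class of $\sigma$ up to finitely many possibilities.
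\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The deformation of operator algebras by group cocycles goes back to Rieffel \cite{Rie} and has been extended to coactions of general groups in \cite{Yam,BNS}. Buss and Echterhoff \cite{BE} carry it out directly on Fell bundles, with twists $\sigma=(\T\into G_\sigma\onto G)$ as parameters. The basic example is the trivial line bundle over a discrete group $G$. Its deformations give the twisted group algebras $C_r^*(G,\sigma)$ and their weak closures $L_\sigma(G)$. The results of \cite[\S\S7,8]{BE} describe what a deformation preserves. If $G$ is hyperbolic, then $G$ is exact and satisfies the Baum--Connes conjecture with coefficients \cite{Laf}, so a homotopy of twists gives a continuous field with constant $K$-theory. Here we study the opposite question: how many twists, over how many groups, can give the same algebra?

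For trivial twists this is Connes' rigidity problem. Connes showed that $L(G)$ has countable fundamental group and countable outer automorphism group if $G$ is ICC and has property (T) \cite{Con1}, and he conjectured that $L(G)$ then determines $G$ \cite{Con2}. Popa \cite{Pop}, building on \cite{Oz1}, proved that $G\mapsto L(G)$ is countable-to-one on such groups, and he later asked whether it is finite-to-one. The conjecture was disproved in \cite{OAI1,Zho}, and by \cite{OAI1} the finite-to-one statement fails in general as well. There are also twisted group factors with property (T) and nontrivial fundamental group \cite{Fund}. Positive results have relied on special algebraic structure. They concern wreath-like products \cite{CIOS} and, with arbitrary twists, lattices over local fields \cite{OAI2}. Property (T) factors with trivial fundamental group were first found in \cite{CDHK}, and superrigid twisted group factors in \cite{DV}. For a general hyperbolic group with property (T), for instance a random one, we know of no earlier bound on the number of groups with the same factor other than countability.

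The purpose of this paper is to prove finiteness from negative curvature and property (T) alone. Let $G$ be an ICC group with property (T), and suppose that $M=L_\sigma(G)$ embeds into an amplification of a twisted group algebra of a finite product of hyperbolic groups. Our main result, Theorem \ref{thm-main}, says that \emph{up to unitary conjugacy there are only finitely many ways to write an amplification $M^t$, with $t$ below a given bound, as a twisted group algebra of an ICC group.} Nothing else is assumed about the second group or its twist. The theorem covers all twists over ICC hyperbolic groups with property (T), and the untwisted factors of all ICC subgroups with property (T) of products of hyperbolic groups. It implies that $M$ has trivial fundamental group and that the automorphisms of the twist have finite index in $\Out(M)$.

As in \cite{IPV,Ioa}, a decomposition of $M$ gives a comultiplication, which in the twisted case is an embedding of $M$ into $M\vt\bar M\vt M$. We therefore need a finiteness theorem for representations of $G$ in the algebra of a \emph{product} of hyperbolic groups. The model is the argument of Bestvina and Paulin \cite{Bes,Pau}: infinitely many homomorphisms into a hyperbolic group yield, after rescaling, an action on an $\R$-tree without fixed points. For von Neumann algebras there is no tree. We show instead that the rescaled word length is, in the limit, equivalent to a Dirichlet form (\S\S\ref{sec-boundary},\ref{sec-bounded}). This step was suggested by the duplicity theorem of Hebisch, Kuhn and Steger for free groups \cite{HKS}. Property (T) then gives bounded orbits, and in \S\ref{sec-loc} we construct a substitute for their circumcentre in all factors of the product at once. In \S\ref{sec-bases} we recover a decomposition from its comultiplication, and \S\ref{sec-finite} contains the finiteness theorems.

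\section{Twists, kernels and cuts}\label{sec-prel}

All groups are countable, ICC groups are infinite, and inner products are linear in the second variable. We pass freely between twists and $2$-cocycles. Throughout, $G$ has property (T), $S\ni e$ is a finite symmetric generating set, and $\mu$ is the uniform probability measure on $S$, with convolution powers $\mu^j$. We fix $\varrho<1$ such that
\begin{equation}\label{eq-gap}
\|\pi(\mu)\|\le\varrho
\end{equation}
for every unitary representation $\pi$ of $G$ without nonzero invariant vectors.

\subsection{Algebras of kernels}
Let $H=H_1\times\dots\times H_d$ be a product of infinite hyperbolic groups, and let $\omega$ be a twist over $H$. For $h\in H$ let $|h|_i$ be the word length of the $i$th coordinate, and put $|h|_0=\sum_{i\ge1}|h|_i$. The index $i$ always lies in $\{1,\dots,d\}$ and the index $k$ in $\{0,\dots,d\}$. Let $\cH=\ell^2(\mathbb N)$ and
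\[N=L_\omega(H)\vt\Lb(\cH).\]
We view operators on $\ell^2(H)\otimes\cH$ as kernels $T(g,h)\in\Lb(\cH)$. As in \cite[\S6]{BE}, the twist only affects the translation action on kernels. After conjugating with the inversion of $H$, the algebra $N$ is the fixed-point algebra of an action $\beta_m=\Ad(U_m\otimes1)$ of $H$, where $U_m\delta_g\in\T\delta_{mg}$. It carries the trace $\Tr(x)=\Tr_{\cH}x(e,e)$.

Let $B_i$ be the fixed-point algebra of $\widehat H_i=\prod_{l\ne i}H_l$. It contains $N$ and $\ell^\infty(H_i)$, and it carries the $H_i$-invariant trace $\Tr_i(T)=\sum_{h\in H_i}\Tr_\cH T(h,h)$. The minimal projections of $\ell^\infty(H_i)$ are equivalent in $B_i$, so there is a trace-preserving isomorphism
\begin{equation}\label{eq-Bi}
B_i\cong L_\omega(\widehat H_i)\vt\Lb(\ell^2(H_i)\otimes\cH).
\end{equation}
By restricting kernels to the column $e$, respectively to the columns in $H_i$, we identify $L^2(N)$ and $L^2(B_i)$ with the Hilbert--Schmidt operators from $\cH$, respectively $\ell^2(H_i)\otimes\cH$, into $\ell^2(H)\otimes\cH$. On both spaces let $P^k_R$ be the projection which keeps the rows $g$ with $|g|_k\le R$. A unitary $\cH\cong\ell^2(H_i)\otimes\cH$ gives a unitary of left $N$-modules
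\begin{equation}\label{eq-ident}
L^2(B_i)\cong L^2(N)
\end{equation}
which commutes with all $P^k_R$.

\begin{definition}
A \emph{$\sigma$-representation} of $G$ in $N$ is a map $\theta\colon G\to\cU(pNp)$ with $\theta(g)\theta(h)=\sigma(g,h)\theta(gh)$, where $p$ is a projection with $0<\Tr(p)<\infty$. We put $\dim\theta=\Tr(p)$. A \emph{frame} for $\theta$ is an element $v\in N$ with $vv^*=p$, and we then call $v^*\theta v$ \emph{equivalent} to $\theta$. We call $\theta$ \emph{irreducible} if $\theta(G)'\cap pNp=\C p$. We call it \emph{weakly mixing} if, for every $i$, the unitary representation $\Ad\theta$ on $pL^2(B_i)p$ has no nonzero invariant vector.
\end{definition}

Weak mixing means that no nonzero projection of finite trace in any $pB_ip$ commutes with $\theta(G)$. It passes to subrepresentations and to equivalent representations.

\begin{lemma}\label{lem-Ozawa}
For $\phi\in C_c^\infty(\R)$, the Schur multipliers with kernels $\phi(|g^{-1}h|_k/R)$ are completely bounded, uniformly in $R\ge1$.
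\end{lemma}
\begin{proof}
By Ozawa's theorem \cite[Theorem 1]{Oz2}, the kernel $z^{|g^{-1}h|_i}$ has Schur norm at most $C|1-z|/(1-|z|)$ for $|z|<1$. For $z=\exp((-1+\mathrm i\xi)/R)$ this is at most $C'(1+|\xi|)$. Now write $\phi(s)=\int f(\xi)e^{(-1+\mathrm i\xi)s}\,d\xi$ with a Schwartz function $f$.
\end{proof}

\subsection{Cuts}
Let $\Gamma=H_i$, with Gromov compactification $\bar\Gamma=\Gamma\cup\partial\Gamma$. We call $a,b\in\ell^\infty(\Gamma)$ \emph{separated} if their supports have disjoint closures in $\bar\Gamma$. The Gromov product is then bounded between the supports. So there is a constant $C$ with
\begin{equation}\label{eq-Gromov}
|g|+|h|\le|g^{-1}h|+C\qquad\text{if }b(g)a(h)\ne0,
\end{equation}
and in this case $e$ lies within $C$ of every geodesic from $g$ to $h$. Counting the points near a geodesic, we obtain for $x\in L^2(N)$ and $0\le R\le\infty$
\begin{equation}\label{eq-cut}
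\|1_{\{|\cdot|\le R\}}\,bxa\|_{L^2(B_i)}^2\le C\sum_{g\in H}\big(1+\min(R,|g|_i)\big)\|x(g,e)\|_2^2 .
\end{equation}

Consider the pairs $(g,h)$ in $\Gamma\setminus\{e\}$ such that $e$ lies on a geodesic from $g$ to $h$. Their closure in $\bar\Gamma\times\bar\Gamma$ misses the diagonal. By compactness we can fix finitely many separated pairs $(a_\iota,b_\iota)_{\iota\in I}$ of continuous functions $\bar\Gamma\to[0,1]$ such that each point $(g,h)$ of this closure satisfies $b_\iota(g)=a_\iota(h)=1$ for some $\iota$. We arrange that an involution of $I$ exchanges $a_\iota$ and $b_\iota$. For $j=(m,\iota)\in\Gamma\times I$ write $m_j=m$, $a_j(g)=a_\iota(m^{-1}g)$ and $b_j(g)=b_\iota(m^{-1}g)$, and put
\[\lambda(h)=\sum_jb_j(e)^2a_j(h)^2 .\]
Then $\lambda(h^{-1})=\lambda(h)$, and
\begin{equation}\label{eq-lambda}
|h|-1\le\lambda(h)\le C(1+|h|),\qquad\sum_\iota\|b_\iota xa_\iota\|_2^2=\sum_{g\in H}\lambda(g_i)\|x(g,e)\|_2^2 .
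\end{equation}

\subsection{Rescaled limits}\label{subsec-limits}
Fix numbers $t_n>0$ and $1\le R_n\to\infty$. All limits in $n$ are taken along a free ultrafilter. In the $n$th coordinate we use the trace $\Tr/t_n$ on $N$ and the trace $\Tr_i/(t_nR_n)$ on $B_i$. Let $\fL$ and $\fH_i$ be the ultraproducts of the resulting spaces $L^2(N)$ and $L^2(B_i)$. After rescaling, \eqref{eq-ident} identifies $\fH_i$ with $\fL$ as a left module. We write $\|\cdot\|_2$ for all Hilbert space norms.

Let $\fN$ be the $*$-algebra of sequences in $N$ which are bounded both in operator norm and in $2$-norm. An element of $\fN$ is \emph{null} if it vanishes in $\fL$. On $\fL$ and $\fH_i$ we write $P^k_\ell$ for the sequence $(P^k_{\ell R_n})_n$. We say that $x\in\fL$ has \emph{$k$-length at most $\ell$} if $P^k_\ell x=x$. Let $\fD_i\subseteq\fN$ be the $*$-algebra of those $x$ for which there is an $\ell$ with $P^i_{\ell R_n}x_n=x_n$ for all $n$.

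The multipliers of Lemma \ref{lem-Ozawa} with $R=R_n$ give maps $\fm^k_\phi\colon\fN\to\fN$. They show that an element of $\fN$ of finite $i$-length agrees with an element of $\fD_i$ up to a null element. They also show that a product of elements of $\fN$ of $k$-lengths at most $\ell_1$ and $\ell_2$ has $k$-length at most $\ell$, for every $\ell>\ell_1+\ell_2$.

The space $\fH_i$ is a bimodule over $\mathbb A=\ell^\infty(\mathbb N,B_i)$. Let $\mathbb I\subseteq\mathbb A$ be the ideal of sequences which are bounded in $2$-norm, and let $\mathbb I_0\subseteq\mathbb I$ consist of those which vanish in $\fH_i$. The norm closure $\bar{\mathbb I}_0$ annihilates the image of $\mathbb I$ in $\fH_i$. The following is a form of Kasparov's lemma on pseudolocal operators.

\begin{lemma}\label{lem-Kasparov}
If $x\in\fD_i$ and $f\in C(\bar\Gamma)$, then $[f,x]\in\bar{\mathbb I}$. If $x$ is also null, then $[f,x]\in\bar{\mathbb I}_0$.
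\end{lemma}
\begin{proof}
Let $f$ be real, and let $\chi_l$ be the indicator function of $f^{-1}[l\eps,(l+1)\eps)$. For $|l-l'|\ge2$ the functions $\chi_l$ and $\chi_{l'}$ are separated, so $\chi_lx\chi_{l'}$ lies in the relevant ideal by \eqref{eq-cut}. Modulo this ideal, the commutator of $x$ with $\sum_ll\eps\chi_l$ is $\eps\sum_l(\chi_{l+1}x\chi_l-\chi_lx\chi_{l+1})$, which has norm at most $2\eps\|x\|$. Let $\eps\to0$.
\end{proof}

\section{Boundary actions}\label{sec-boundary}

We keep $\Gamma=H_i$ and fix a compatible metric on $\bar\Gamma$. We begin with a way of averaging along geodesic rays. Choose a smooth function $w\ge0$ supported in $[1,2]$ with $\int w=1$, and put
\[w_L(m)=L^{-1}w(\lambda(m)/L),\qquad\varpi_L(j)=w_L(m_j)\,b_j(e)^2 .\]

\begin{lemma}\label{lem-weights}
The following hold as $L\to\infty$, uniformly in $j$ and in $\xi\in\partial\Gamma$.
\begin{enumerate}
\item If $\varpi_L(j)\ne0$, the diameter of $\supp a_j\cup\{m_j\}$ tends to $0$.
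\item There are $O(L)$ indices $j$ with $\varpi_L(j)a_j(\xi)\ne0$.
\item $\sum_j\varpi_L(j)a_j(\xi)^2\to1$.
\item For each $g\in\Gamma$ we have $\varpi_L(gj)-\varpi_L(j)=o(1/L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $b_j(e)a_j(\xi)\ne0$ with $\xi\in\bar\Gamma$, then $m_j$ is at bounded distance from a geodesic from $e$ to $\xi$. On the support of $w_L$ the word length is comparable to $L$. This gives (1) and (2).

Put $s(r)=\sum_{|m_j|\le r}b_j(e)^2a_j(\xi)^2$. This function has bounded increments and tends to infinity. Let $m$ be at bounded distance from a ray to $\xi$. The nonzero terms of $\lambda(m)$ have $m_j$ at bounded distance from the first $|m|$ points of the ray. By uniform continuity, $a_j(m)-a_j(\xi)$ is small for these terms once $|m|-|m_j|$ is large. Hence $\lambda(m)=s(|m|)+o(|m|)$. So the sum in (3) is a Riemann sum for $\int w$, up to $o(1)$.

Finally, $b_j(g^{-1})-b_j(e)\to0$ as $|m_j|\to\infty$. Since $\lambda(gm)=\sum_jb_j(g^{-1})^2a_j(m)^2$, it follows that $\lambda(gm)-\lambda(m)=o(|m|)$. These two facts give (4).
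\end{proof}

Now let $(\cM,\tau)$ be a von Neumann algebra with a faithful normal semifinite trace. Let $\beta$ be a trace-preserving action of $\Gamma$ on $\cM$, and let $C(\partial\Gamma)\to\cM$ be a unital equivariant $*$-homomorphism, which we omit from the notation. Let $\cE$ be the set of $x\in\cM^\Gamma$ such that $bxa\in L^2(\cM)$ for all $a,b\in C(\partial\Gamma)$ with disjoint supports. It is a $*$-algebra, because
\begin{equation}\label{eq-Leibniz}
bxya=(bxf)\,ya+bx\,((1-f)ya),
\end{equation}
where $f=1$ near $\supp a$ and $f=0$ near $\supp b$. We embed $\cM$ diagonally into $\cM^I$, equip the latter with the sum of the traces, and put
\[X(x)=(b_\iota xa_\iota)_{\iota\in I},\qquad\psi(x,y)=\tau(X(x)^*X(y)),\qquad\psi(x)=\psi(x,x).\]

\begin{proposition}\label{prop-boundary}
Let $x=x^*\in\cE$, and let $f$ be a real polynomial with $|f'|\le1$ on $[-\|x\|,\|x\|]$. Then $\psi(f(x))\le\psi(x)$.
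\end{proposition}
\begin{proof}
Let $\cC=\cM^\Gamma\cap C(\partial\Gamma)'$. The map $X$ is $\cC$-bimodular and vanishes on $\cC$. Conversely, let $X(x)=0$. Then $b_jxa_j=0$ for all $j$. The sets $\{b_j>0\}\times\{a_j>0\}$ cover the complement of the diagonal in $\partial\Gamma\times\partial\Gamma$. So $x$ vanishes between the spectral projections of any two disjoint closed sets, and $x\in\cC$ as in Lemma \ref{lem-Kasparov}. We will construct a conditional expectation onto $\cC$ and a trace on $\cC$ for which $\psi$ is the trace of the conditional variance.

\emph{Step 1: the expectation.} For $Z=(Z_\iota)\in\cM^I$ put
\[E_L(Z)=\sum_{j=(m,\iota)}\varpi_L(j)\,a_j\beta_m(Z_\iota)a_j .\]
These maps are completely positive and $\cC$-bimodular, and $E_L(1)\to1$ by Lemma \ref{lem-weights}(3). By (2) and (4) we have $\|\beta_g(E_L(Z))-E_L(Z)\|\to0$. By (1) we have $\|[f,E_L(Z)]\|\to0$ for $f\in C(\partial\Gamma)$. A pointwise weak cluster point $E$ is therefore a conditional expectation of $\cM^I$ onto $\cC$, not necessarily normal.

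\emph{Step 2: invariance.} We claim that
\begin{equation}\label{eq-flow}
\tau\big(X(s)^*X(x)E(Z)\big)=\tau\big(X(s)^*X(x)Z\big)\qquad(s,x\in\cE,\ Z\in\cM^I).
\end{equation}
With $E_L$ in place of $E$, the left side is
\[\sum_{\iota}\sum_{j=(m,\kappa)}\varpi_L(j)\,\tau\big(a_ja_\iota s^*b_\iota^2xa_\iota a_j\,\beta_m(Z_\kappa)\big).\]
Choose $\tilde a_\iota\in C(\bar\Gamma)$ separated from $b_\iota$ and equal to $1$ near $\supp a_\iota$. By (1), both $a_\iota a_j$ and $a_\iota(m)a_j$ are multiples of $\tilde a_\iota a_j$ for large $L$, by factors whose difference tends to $0$ uniformly. By (3) the sums $\sum_j\varpi_L(j)\|b_\iota x\tilde a_\iota a_j\|_2^2$ are bounded, and likewise for $s$. So by the Cauchy--Schwarz inequality we may replace $a_\iota a_j$ by $a_\iota(m)a_j$ in both places, with error $o(1)$. Now apply $\beta_{m^{-1}}$ to each term and sum over $l=(m^{-1},\iota)$. As $w_L$ is symmetric, we get
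\[\sum_\kappa\tau(a_\kappa s^*f_{L,\kappa}\,xa_\kappa Z_\kappa),\qquad f_{L,\kappa}=\sum_lw_L(m_l)\,a_l(e)^2\,b_\kappa(m_l)^2\,b_l^2 .\]
By (1) and (3), with $a$ and $b$ exchanged, $f_{L,\kappa}\to b_\kappa^2$ uniformly on $\partial\Gamma$, and the supports eventually lie in a fixed compact set disjoint from $\supp a_\kappa$. This proves \eqref{eq-flow}.

\emph{Step 3: two inner products.} For $y,z\in\cE$ define elements of $\cC$ by
\[A(y,z)=E(X(y)^*X(z)),\qquad V(y,z)=E(y^*z)-E(y)^*E(z),\]
and write $A_y=A(y,y)$ and $V_y=V(y,y)$. Both are $\cC$-valued semi-inner products on the right $\cC$-module $\cE$. They vanish if one argument lies in $\cC$, and $V(y,cz)=V(c^*y,z)$ for $c\in\cC$. By \eqref{eq-flow},
\begin{equation}\label{eq-four}
\psi(s,xA(y,z))=\tau\big(X(s)^*X(x)X(y)^*X(z)\big)=\psi(y,zA(s,x)).
\end{equation}
In particular $A_y=0$ implies $X(y)=0$. The same holds for $V_y$. Indeed, if $V_y=0$, apply \eqref{eq-flow} to $s=x=y_0=y-E(y)$ and $Z=y_0^*y_0$. This gives $y_0a_\iota y_0^*b_\iota=0$, and hence $b_\iota y_0a_\iota=0$.

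Since $X(x^*)$ equals $X(x)^*$ up to the involution of $I$, we have $\psi(s,cz)=\psi(z^*,s^*c)$ for $c\in\cC$. Take $c=A(x^*,y^*)$. Then \eqref{eq-four} and the trace property give
\[\psi(s,A(x^*,y^*)z)=\tau\big(X(z)X(s)^*X(x)X(y)^*\big)=\psi(s,xA(y,z)).\]
As $s$ is arbitrary, $xA(y,z)-A(x^*,y^*)z\in\cC$. Using this twice,
\begin{equation}\label{eq-AV}
V_yA_z=V(y,A(y^*,z^*)z)=V(A(z^*,y^*)y,z)=V(zA_y,z)=A_yV_z .
\end{equation}
By \eqref{eq-four} and \eqref{eq-AV} we have, for every $s\in\cE$,
\[\psi(y,yV_zA_s)=\psi(s,sA_yV_z)=\psi(s,sV_yA_z)=\psi(zV_y,zA_s).\]
Let $c=A_{yV_z}+A_z$. Then $c(c+\eps)^{-1}$ is a sum of two elements of the form $A_s$, and it increases to the support projection $q$ of $c$ as $\eps\to0$. For $s\in\{yV_z,z\}$ we have $A_{s(1-q)}=0$, so $X(s)q=X(s)$. In the limit we obtain
\begin{equation}\label{eq-sym}
\psi(y,yV_z)=\psi(z,zV_y).
\end{equation}

\emph{Step 4: the trace.} Choose a maximal family $\mathcal Z\subseteq\cE$ such that the $V_z$, $z\in\mathcal Z$, are mutually orthogonal nonzero projections, and let $q$ now be their sum. Let $y'=y(1-q)$ with $y\in\cE$. If $V_{y'}\ne0$, we could enlarge $\mathcal Z$ by $y'$ times a bounded Borel function of $V_{y'}$. Hence $V_{y'}=0$, and $X(y)q=X(y)$. Define a normal weight on $\cC$ by $\tr(c)=\sum_{z\in\mathcal Z}\psi(z,zc)$. By \eqref{eq-sym},
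\[\tr(V_y)=\sum_{z\in\mathcal Z}\psi(y,yV_z)=\psi(y).\]
This weight is a trace, since
\[\tr(c^*c)=\sum_z\psi(zc^*)=\sum_z\tr(cV_zc^*)=\sum_{z,z'}\psi(z'c,z'cV_z)=\sum_{z'}\psi(z'c)=\tr(cc^*).\]
The Stinespring dilation of $E$ represents $\cM^\Gamma$ together with a projection $e$ such that $exe=E(x)e$. The von Neumann algebra $\mathcal P$ which they generate has $e\mathcal Pe=\cC e\cong\cC$, so $\tr$ extends to a normal trace on $\mathcal P$. For $x\in\cE$ we get
\[\tr\big([x,e]^*[x,e]\big)=\tr(V_x)+\tr(V_{x^*})=2\psi(x).\]
Thus $\psi(x)=\|\partial x\|_2^2$ for a derivation $\partial$ into a Hilbert bimodule. For self-adjoint $x$, the vector $\partial f(x)$ is obtained from $\partial x$ by applying the divided difference of $f$, evaluated at the commuting left and right actions of $x$. This operator has norm at most $1$.
\end{proof}

\section{Bounded orbits}\label{sec-bounded}

We return to the setting of \S\ref{subsec-limits}. For $x\in\fD_i$ put $\psi(x)=\sum_\iota\|b_\iota xa_\iota\|_{\fH_i}^2$.

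\begin{proposition}\label{prop-Dirichlet}
Let $x=x^*\in\fD_i$, and let $f$ be a real polynomial with $f(0)=0$ and $|f'|\le1$ on $[-\|x\|,\|x\|]$. Then $\psi(f(x))\le\psi(x)$.
\end{proposition}
\begin{proof}
Let $\mathbb F\subseteq\mathbb I$ be the ideal of sequences whose support projections have bounded rescaled trace. It is norm dense in $\mathbb I$. Write $\fH_i=\fH'\oplus\fH''$, where $\fH'$ is the closure of the image of $\mathbb F$. Both summands are $\mathbb A$-bimodules, and $\bar{\mathbb I}$ annihilates $\fH''$ on both sides. Accordingly $\psi=\psi'+\psi''$, and we treat the two terms separately.

By Lemma \ref{lem-Kasparov}, the left actions of $\fD_i$ and $C(\bar\Gamma)$ on $\fH''$ commute, and so do the right actions. Hence \eqref{eq-Leibniz} gives $(bxya)''=(bxa)''y+x(bya)''$. So $\psi''$ is the squared norm of a derivation, and the inequality for $\psi''$ follows as above.

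The image of $\mathbb F$ in $\fH'$ is a Hilbert algebra. Let $\cM_0$ be its left von Neumann algebra, with the canonical trace and the action of $\Gamma$ induced by $\beta$. Left multiplication gives an equivariant $*$-homomorphism $\pi\colon\mathbb A\to\cM_0$. For $T\in\mathbb I$ the operator $\pi(T)$ lies in $L^2(\cM_0)=\fH'$, where it equals the component of $T$ in $\fH'$. Put $q=1-\sum_{g\in\Gamma}\pi(\delta_g)$ and $\cM=q\cM_0q$. Then $C(\bar\Gamma)\to\cM$ factors through $C(\partial\Gamma)$. Since $R_n\to\infty$, we have $\delta_gx,x\delta_g\in\mathbb I_0$ for $x\in\fD_i$, so $\pi(x)\in\cM$. By \eqref{eq-cut} we have $\pi(x)\in\cE$, and $\psi'(x)=\psi(\pi(x))$. Now apply Proposition \ref{prop-boundary}.
\end{proof}

From now on $\theta_n$ is a sequence of $\sigma$-representations, $t_n=\dim\theta_n$, and we write $u_g=(\theta_n(g))_n\in\fN$ and $p=u_e$. Thus $\|u_g\|_2=1$. The passage from a contraction property to a positive resolvent in the next proof is the Beurling--Deny argument (see \cite{DL}). For its use with property (T) compare \cite{Pet}.

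\begin{proposition}\label{prop-bounded}
There is a constant $C_0$, depending only on $H$ and $\varrho$, with the following property. If $\eps>0$ and $\|(1-P^0_1)u_s\|_2^2\le\eps$ for all $s\in S$, then $\|(1-P^0_{d/\eps})u_g\|_2^2\le C_0\eps$ for all $g\in G$.
\end{proposition}
\begin{proof}
Fix $i$. For $x\in\fL$ put
\[Q(x)=\inf\{\|x-z\|_2^2+\eps\psi(z):z\in\fD_i\}.\]
This is the squared distance from $(x,0)$ to the graph of $z\mapsto(\eps^{1/2}b_\iota za_\iota)_\iota$. So there is a positive contraction $J$ on $\fL$ such that $Q(x)=\|x\|_2^2-\langle x,Jx\rangle$, and every minimizing sequence converges to $Jx$.

Let $x,y\in\fN$ be positive with bounded rescaled traces. We claim that $\langle y,Jx\rangle\ge0$. Since $\psi(z^*)=\psi(z)$, we may restrict the infimum to self-adjoint $z$. Given such a $z$ and $\alpha>0$, choose $f$ as in Proposition \ref{prop-Dirichlet} with $f(s)\ge|s|-\alpha$ on $[-\|z\|,\|z\|]$. Then $\psi(f(z))\le\psi(z)$ and $\|f(z)\|_2\le\|z\|_2$, while
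\[\langle x,f(z)\rangle\ge\langle x,z\rangle-\alpha\|x\|_1,\qquad\langle y,f(z)\rangle\ge-\alpha\|y\|_1 .\]
So there is a minimizing sequence of elements $f(z)$ with $\alpha\to0$, and the claim follows.

Matrices over $N$ form an algebra of the same kind, on which $J$ acts entrywise. Apply the claim to the positive matrices $[u_{g_a}^*u_{g_b}]$ and $[c_a\bar c_bu_{g_a}^*u_{g_b}]$, where $c_a\in\C$. The cocycle cancels, and we see that $\varphi(g)=\langle u_g,Ju_g\rangle=1-Q(u_g)$ is positive definite on $G$.

Take $z=\fm^i_\phi(u_s)$, where $0\le\phi\le1$ equals $1$ on $[0,1]$ and vanishes beyond $2$. By \eqref{eq-lambda} this gives $Q(u_s)\le C\eps$ for $s\in S$. Write $\varphi(g)=\langle\zeta,\pi(g)\zeta\rangle$, and let $\zeta_1$ be the component of $\zeta$ orthogonal to the invariant vectors. Then $(1-\varrho)\|\zeta_1\|^2\le C\eps$ by \eqref{eq-gap}, and $\varphi(g)\ge\varphi(e)-2\|\zeta_1\|^2$. Hence $Q(u_g)\le C'\eps$ for all $g$.

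Finally, \eqref{eq-lambda} gives $\eps\psi(z)\ge\|(1-P^i_{1/\eps})z\|_2^2$, so that $\|(1-P^i_{1/\eps})x\|_2^2\le2Q(x)$. Summing over $i$ finishes the proof.
\end{proof}

\section{Localization}\label{sec-loc}

The aim of this section is the following theorem.

\begin{theorem}\label{thm-loc}
For every $\eps>0$ there is an $R$ such that every irreducible weakly mixing $\sigma$-representation $\theta$ of $G$ in $N$ has a frame $v$ with
\[\|(1-P^0_R)(v^*\theta(s)v)\|_{L^2(N,\Tr)}^2\le\eps\dim\theta\qquad(s\in S).\]
\end{theorem}

We keep the notation of \S\ref{sec-bounded} and assume that all $\theta_n$ are weakly mixing. Let $r$ be the sequence of functions $|\cdot|/R_n$ on $\Gamma=H_i$.

\subsection{Normal vectors}
We call $Z\in\fH_i$ \emph{normal} if $qZ=0$ for every null $q\in\fN$. The normal vectors form a closed subspace. It is invariant under left multiplication by bounded sequences in $N$ and under right multiplication by $\mathbb A$.

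Under \eqref{eq-ident}, a normal vector corresponds to a vector $\zeta\in\fL$ in the closure of $\fN$. Indeed, the spectral projections $1_{\{|\zeta_n^*|>c_n\}}$ form a null element whenever $1\le c_n\to\infty$. So the truncations $1_{\{|\zeta^*|\le c\}}\zeta$ converge to $\zeta$ as $c\to\infty$.

\begin{lemma}\label{lem-normal}
Let $x\in\fD_i$, let $a,b\in C(\bar\Gamma)$ be separated, and let $\varphi_1,\varphi_2\in C_b(\R)$. Put $Z=\varphi_1(r)\,bxa\,\varphi_2(r)$. Then $fyZ$ is normal for all $f\in C(\bar\Gamma)$ and $y\in\fD_i\cup\{1\}$.
\end{lemma}
\begin{proof}
On the support of the kernel $bxa$ we have $|g|_i=|g^{-1}h|_i-|h|_i+O(1)$, and all three lengths are $O(R_n)$. By the Stone--Weierstrass theorem, $Z$ is therefore a limit of sums of vectors $b\,\fm^i_\phi(x)\,a\,\varphi(r)$. So we may assume $Z=bxa$.

The rows of $Z'=fybxa$ then satisfy $|g|_i=O(R_n)$. Hence $\|qZ'\|_2^2=\langle Z',\fm^i_\phi(q^*q)Z'\rangle$ if $\phi=1$ on a long enough interval. It thus suffices to show $qZ'=0$ for null $q\in\fD_i$. Choose $\tilde b\in C(\bar\Gamma)$ such that $(b,1-\tilde b)$ and $(\tilde b,a)$ are separated, and put $q'=qy$. By Lemma \ref{lem-Kasparov} we have in $\fH_i$
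\[qfyb\,(\tilde bxa)=fbq'\,(\tilde bxa)=f\,(bq'xa)-f\,\big(bq'(1-\tilde b)\big)xa .\]
Both terms vanish by \eqref{eq-cut}, because $q'x$ and $q'$ are null elements of $\fD_i$.
\end{proof}

\begin{lemma}\label{lem-mixing}
Let $Z\in\fH_i$ be normal and $\eps>0$. There is a $j$ such that, for almost all $n$ with respect to the ultrafilter,
\[\sum_{\gamma\in G}\mu^j(\gamma)\,|\langle y_\gamma Z_n\theta_n(\gamma),\Xi\rangle|\le\eps\]
for all $\Xi\in L^2(B_i)$ and $y_\gamma\in N$ with $\|\Xi\|_2,\|y_\gamma\|,\|y_\gamma\|_2\le1$.
\end{lemma}
\begin{proof}
We drop the index $n$. Let $\zeta,\xi\in L^2(N)$ correspond to $Z,\Xi$. By approximation we may assume that $\zeta$ is bounded uniformly in $n$. The projection $q=1_{\{|\xi^*|>c\}}$ has $\|q\|_2\le1/c$, so $q\Xi$ contributes at most $\|\zeta\|/c$. We may therefore also assume $\|\xi\|\le c$, with $c$ fixed.

The operator-valued weight $\mathbf T=R_n^{-1}\sum_{m\in\Gamma}\beta_m$ from $B_i$ to $N$ preserves the rescaled traces. It satisfies $\mathbf T(ZZ^*)=\zeta\zeta^*$ and $\mathbf T(\Xi\Xi^*)=\xi\xi^*$. For $u=\theta(\gamma)$ we have
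\[|\langle y_\gamma Zu,\Xi\rangle|^2\le\|\mathbf T(\Xi u^*Z^*)\|_2^2=R_n^{-1}\sum_{m\in\Gamma}\big\langle Z^*\beta_m(Z),\,u\,\Xi^*\beta_m(\Xi)\,u^*\big\rangle .\]
The right side is a matrix coefficient of a multiple of $\Ad\theta$ on $pL^2(B_i)p$. By the same formula with $u=1$, the two vectors have norms at most $\|\zeta\zeta^*\|_2$ and $\|\xi\xi^*\|_2$. So its $\mu^j$-average is $O(\varrho^j)$.
\end{proof}

\subsection{Centres}
Fix integers $M_n\to\infty$, and put $\nu_n=M_n^{-1}\sum_{0\le j<M_n}\mu^j$. We write $\EE_g$ for the average with respect to $\nu_n$, taken in the $n$th coordinate. The next lemma is a finite form of the double ergodicity of Poisson boundaries \cite{BM,Kai}.

\begin{lemma}\label{lem-ergodic}
Let $\pi_n$ be unitary representations of $G$ on $\mathcal K_n$ without nonzero invariant vectors. Let $\Xi_n\colon G\times G\to\mathcal K_n$ be equivariant maps with values in the unit ball. Then $\|\EE_{g,g'}\Xi_n(g,\gamma g')\|\to0$ for every $\gamma\in G$.
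\end{lemma}
\begin{proof}
Let $(s_l)_{l\in\mathbb Z}$ be independent with law $\mu$, and define $w_l$ by $w_0=e$ and $w_l=w_{l-1}s_l$. On square-integrable $\mathcal K_n$-valued random vectors, let $U$ be the shift followed by $\pi_n(s_1)$. It is unitary and maps $\Xi_n(w_a,w_b)$ to $\Xi_n(w_{a+1},w_{b+1})$. Choose $j$ with $\mu^j(\gamma)>0$, and put
\[Y=M_n^{-2}\sum_{0\le a,b<M_n}\Xi_n(w_{-a},w_{j+b}).\]
Then $\|UY-Y\|\le4/M_n$. For a unit vector $\zeta\in\mathcal K_n$ let $F=1_{\{w_j=\gamma\}}\zeta$. Then
\[\langle F,Y\rangle=\mu^j(\gamma)\langle\zeta,\EE_{g,g'}\Xi_n(g,\gamma g')\rangle,\]
and $|\langle F,U^lF\rangle|\le\varrho^{l-j}$ for $l\ge j$. Replacing $F$ by the mean of $F,UF,\dots,U^{L-1}F$ gives $|\langle F,Y\rangle|\le C_jL^{-1/2}+4L/M_n$ for every $L$.
\end{proof}

We define the \emph{radius} $\ell_k\in[0,\infty]$ as the infimum of all $\ell\ge0$ for which some $\eta\in\fN$ satisfies $\lim_n\EE_g\|P^k_\ell(u_g^*\eta)\|_2^2>0$. For $\phi\in C_c^\infty(\R)$ with $0\le\phi\le1$ we put
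\[F^k_\phi\eta=\EE_g\,u_g\,\fm^k_\phi(u_g^*\eta).\]
This is a positive contraction on $\fL$ which maps $\fN$ into $p\fN$. It does not vanish on $\fN$ if $\phi=1$ on $[0,\ell]$ for some $\ell>\ell_k$.

If $\phi$ vanishes just beyond $\ell_k$, one should think of $F^k_\phi\eta$ as a point near the circumcentre of the orbit. In a tree two such points are close, since otherwise a point between them would have a smaller radius. The next lemma plays the role of this observation.

\begin{lemma}\label{lem-short}
Let $k\in\{0,i\}$, $\eta\in\fN$ and $y_g=\fm^k_\phi(u_g^*\eta)$, where $\phi$ vanishes beyond $\ell$. Let $f,b$ be separated, let $\bb$ be a sequence of indicator functions of subsets of $\{b\ne0,\ r\ge\delta\}$, and suppose $\ell-\delta<\ell_k$. Then $\EE_g\,u_gfy_g\bb\in\fH_i$ is orthogonal to all normal vectors. It is zero if $\delta>\ell$.
\end{lemma}
\begin{proof}
By \eqref{eq-cut} the vectors $fy_g\bb$ are uniformly bounded in $2$-norm. Choose $\ell-\delta<\ell'<\ell_k$, with $\ell'<0$ if $\delta>\ell$. By \eqref{eq-Gromov} these vectors are fixed by $P^k_{\ell'}$ for large $n$. This proves the second claim. For the first, note that $\lim_n\EE_g\|P^k_{\ell'}(u_g^*Z)\|_2^2=0$ for normal $Z$, since $Z$ corresponds to a vector in the closure of $\fN$.
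\end{proof}

To detect length we use the following test vectors. Fix $\delta>0$ and continuous functions $\varphi_1,\varphi_2\colon\R\to[0,1]$. We require that $\varphi_1$ is supported in $[\delta,2\delta]$ and equals $1$ on its middle third, and that $\varphi_2$ is supported in $[\delta,\infty)$ and equals $1$ on $[2\delta,\infty)$. For $(a,b)=(a_\iota,b_\iota)$ and $x\in\fN$ put
\[Z=\varphi_1(r)\,bxa\,\varphi_2(r),\qquad\bb=1_{\{b\ne0,\ \delta\le r\le2\delta\}},\qquad\ba=1_{\{a\ne0,\ r\ge\delta\}} .\]
By \eqref{eq-cut}, both $Z$ and $\bb x\ba$ have norm $O(\|x\|_2)$ in $\fH_i$. By the choice of the pairs $(a_\iota,b_\iota)$,
\begin{equation}\label{eq-test}
\sum_{\iota\in I}\langle Z,\bb x\ba\rangle\ge\frac\delta3\,\|(1-P^i_{4\delta})x\|_2^2 .
\end{equation}
If $x$ has finite $i$-length, we may replace it by an element of $\fD_i$ without changing $Z$. Then Lemma \ref{lem-normal} applies to $Z$ and to $Z^*$. We also fix real functions $f_1,f_2\in C(\bar\Gamma)$ such that $(b,1-f_1)$, $(f_1,f_2)$ and $(1-f_2,a)$ are separated.

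\begin{proposition}\label{prop-one}
Let $\xi=F^i_\phi\eta$ and $\xi'=F^i_{\phi'}\eta'$, where $\eta,\eta'\in\fN$ and $\phi,\phi'$ vanish beyond $\ell\ge0$. Let $\delta>0$ with $\ell-\delta<\ell_i$. Let $\gamma\in G$, and let $z$ be a bounded sequence with $z_n\in\theta_n(G)'\cap p_nNp_n$. Then $x=\xi^*zu_\gamma\xi'$ has $i$-length at most $4\delta$.
\end{proposition}
\begin{proof}
Put $y_g=\fm^i_\phi(u_g^*\eta)$ and $y'_g=\fm^i_{\phi'}(u_g^*\eta')$. Then $\bb x\ba=T_1+T_2+T_3$, where
\begin{align*}
T_1&=\big(\EE_g\,u_g(1-f_1)y_g\bb\big)^*\,zu_\gamma\xi'\ba,\\
T_2&=\EE_{g,g'}\,\bb y_g^*f_1u_g^*\,zu_\gamma\,u_{g'}f_2y'_{g'}\ba,\\
T_3&=\big(\EE_g\,u_gf_1y_g\bb\big)^*\,zu_\gamma\,\EE_{g'}\,u_{g'}(1-f_2)y'_{g'}\ba .
\end{align*}

We first show that $T_2=0$. Let $\chi=1_{\{r\le2\delta+\ell\}}$, so that $\bb y_g^*=\bb y_g^*\chi$. By the factorization of Schur multipliers, $\fm^i_\phi(y)=V^*(y\otimes1)W$, where $V,W$ are columns given by uniformly bounded functions $\Gamma\to\ell^2$. Let $V',W'$ be the columns for $\phi'$, and put
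\[\Xi(g,g')=(u_g\otimes1)\,W\,\big(\chi f_1u_g^*zu_{g'}f_2\big)\,V'^*\,(u_{g'}^*\otimes1).\]
By \eqref{eq-cut} these are uniformly bounded vectors in $pL^2(B_i)p\otimes L^2(\Lb(\ell^2))$. The map $\Xi$ is equivariant for $\Ad u\otimes\id$, which has no invariant vectors by weak mixing. Moreover,
\[T_2=\bb V^*(\eta^*\otimes1)\,\big(\EE_{g,g'}\Xi(g,\gamma g')\big)\,(u_\gamma\eta'\otimes1)W'\ba .\]
So $T_2=0$ by Lemma \ref{lem-ergodic}.

If $\delta>\ell$, then $T_1=T_3=0$ by Lemma \ref{lem-short}, and \eqref{eq-test} gives the result. In particular $x$ always has finite $i$-length. For general $\delta$ we can therefore use Lemma \ref{lem-normal}. It shows that $zu_\gamma\xi'Z^*$ is normal, so $\langle Z,T_1\rangle=0$ by Lemma \ref{lem-short}. It also shows that $\EE_gu_gf_1y_gZ$ is normal: given a null element $q$, choose $g_n\in\supp\nu_n$ which maximizes $\|q_nu_gf_1y_gZ_n\|_2$ in the $n$th coordinate, and apply the lemma to $(y_{g_n})_n\in\fD_i$. Hence $\langle Z,T_3\rangle=0$ by Lemma \ref{lem-short}, and \eqref{eq-test} applies again.
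\end{proof}

\begin{corollary}\label{cor-atomic}
Every weakly mixing $\sigma$-representation $\theta$ is a direct sum of irreducible ones.
\end{corollary}
\begin{proof}
Take $\theta_n=\theta$ and any $R_n\to\infty$. Let $\phi$ equal $1$ near $0$ and vanish beyond $1/8$. If $M_n$ grows slowly enough, then $F^i_\phi p=p$ in $\fL$. Proposition \ref{prop-one} with $\delta=1/4$ shows that every bounded sequence in $\mathcal Q=\theta(G)'\cap pNp$ has $i$-length at most $1$. As $R_n$ was arbitrary, $P^0_R\to1$ uniformly on the unit ball of $\mathcal Q$. There are also finite rank projections $f\in\Lb(\cH)$ with $\|(1-f)p\|_2$ arbitrarily small. So this unit ball is totally bounded in $2$-norm, and $\mathcal Q$ is atomic.
\end{proof}

\subsection{Simultaneous centres}
We now assume that all $\theta_n$ are irreducible. A frame will mean a sequence of frames.

\begin{lemma}\label{lem-frames}
Let $\xi\in p\fN$ be not null. There are frames $v_j$ and uniformly bounded elements $w_j\in\fN$ with $\|v_j-w_j\|_2\to0$ as $j\to\infty$, such that each $w_j$ is a finite sum of terms $u_\gamma\xi c$ with $\gamma\in G$ and $c$ a bounded sequence in $\Lb(\cH)$.
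\end{lemma}
\begin{proof}
We may assume $\|\xi_n\|_2=1$ for all $n$. Choose isometries $s_\gamma\in\Lb(\cH)$, $\gamma\in G\cup\{\infty\}$, with orthogonal ranges, and put $w_j=\sum_\gamma\mu^j(\gamma)^{1/2}u_\gamma\xi s_\gamma^*$. Then $w_jw_j^*=\sum_\gamma\mu^j(\gamma)u_\gamma\xi\xi^*u_\gamma^*$. By irreducibility and \eqref{eq-gap}, $\|w_jw_j^*-p\|_2=O(\varrho^j)$. Write $w_j=(w_jw_j^*)^{1/2}v$ in polar form, and put $v_j=v+(p-vv^*)s_\infty^*$. This is a frame, and $\|v_j-w_j\|_2=\|p-(w_jw_j^*)^{1/2}\|_2\le\|p-w_jw_j^*\|_2$.
\end{proof}

The multiplier $\fm^0_\phi$ does not factorize over $\ell^\infty(H_i)$, so the argument for $T_2$ is not available for it. We compare with a centre in the $i$th factor instead.

\begin{proposition}\label{prop-all}
Suppose $\ell_0<\infty$. Let $\xi=F^0_\phi\eta$, where $\eta\in\fN$ and $\phi$ vanishes beyond $\ell\ge\ell_0$, and let $\ell-\delta<\ell_0$. Then $\xi^*u_\gamma\xi$ has $0$-length at most $9d\delta$ for all $\gamma\in G$.
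\end{proposition}
\begin{proof}
Fix $i$, and note that $\ell_i\le\ell_0$. We first find a frame $v$ with these properties:
\begin{enumerate}
\item[(a)] each $\tilde u_\gamma=v^*u_\gamma v$ has $i$-length at most $\alpha$, for every $\alpha>0$;
\item[(b)] $x=\xi^*v$ has finite $i$-length.
\end{enumerate}
Let $\phi'$ equal $1$ on $[0,\ell]$ and vanish beyond $\ell+1$. Then $0\le F^0_\phi\le F^i_{\phi'}$. So $\xi$ is the limit in $\fL$ of the elements $\xi-(1-F^i_{\phi'})^l\xi\in F^i_{\phi'}\fN$. For $0<\alpha<1$ choose $\xi_\alpha\in F^i_{\phi_\alpha}\fN$ which is not null, where $\phi_\alpha$ vanishes beyond $\ell_i+\alpha/8$. By Proposition \ref{prop-one}, all $\xi_\alpha^*u_\gamma\xi_\alpha$ have $i$-length at most $\alpha$, and all $\xi^*u_\gamma\xi_\alpha$ have $i$-length at most $4(\ell+2)$. Apply Lemma \ref{lem-frames} to $\xi_\alpha$. It gives frames $v$ for which $v^*u_\gamma v$ and $\xi^*v$ satisfy the same two bounds, up to arbitrarily small errors in $2$-norm. A diagonal choice as $\alpha\to0$ gives (a) and (b).

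We claim that $x$ has $i$-length at most $4\delta$. By (b), its test vectors $Z$ and $Z^*$ are normal. With $y_g=\fm^0_\phi(u_g^*\eta)$ and $\chi=1_{\{r\le2\delta+\ell\}}$ we have
\[\bb x\ba=\big(\EE_g\,u_g(1-f_1)y_g\bb\big)^*v\ba+T,\qquad T=\EE_g\,\bb y_g^*\,\chi f_1u_g^*v\ba .\]
The first term is orthogonal to $Z$ by Lemma \ref{lem-short} with $k=0$, since $vZ^*$ is normal.

The terms of the average $T$ are uniformly bounded in $2$-norm, and $\|\nu_n-\mu^j*\nu_n\|_1\to0$ for fixed $j$. So in $T$ we may replace $g$ by $\gamma g$, where $\gamma$ has law $\mu^j$. Up to a scalar of modulus one, $u_{\gamma g}^*v=u_g^*v\tilde u_\gamma^*$. Choose $u'_\gamma\in\fD_i$ such that $\tilde u_\gamma-u'_\gamma$ is null. By (a) and \eqref{eq-cut} we have $(1-f_2)u_\gamma'^*\ba\in\mathbb I_0$. Using \eqref{eq-cut} once more, we obtain
\[\chi f_1u_g^*v\tilde u_\gamma^*\ba=\Xi_gu_\gamma'^*\ba+o(1),\qquad\Xi_g=\chi f_1u_g^*vf_2,\]
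in $2$-norm and uniformly in $g$. The vectors $\Xi_g$ are uniformly bounded in $2$-norm. Since $Z^*$ is normal, $Zu'_\gamma=Z\tilde u_\gamma$. Therefore
\[|\langle Z,T\rangle|\le\lim_n\EE_g\sum_\gamma\mu^j(\gamma)\,|\langle y_{\gamma g}Z\tilde u_\gamma,\Xi_g\rangle| .\]
By Lemma \ref{lem-mixing}, applied to the representations $v_n^*\theta_nv_n$, this is arbitrarily small for suitable $j$. So \eqref{eq-test} proves the claim.

It follows that $\xi^*u_\gamma\xi=x\tilde u_\gamma x^*$ has $i$-length at most $9\delta$. Since $\xi$ does not depend on $i$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-loc}]
We may assume $C_0\eps\le1/2$. For each $\theta$ let $R(\theta)$ be the least integer $R\ge1$ for which a frame as in the theorem exists. Suppose that $R_n=R(\theta_n)\to\infty$. After conjugating with the corresponding frames, Proposition \ref{prop-bounded} applies. It gives $\|P^0_{d/\eps}u_g^*\|_2^2\ge1/2$ for every $g$. If $M_n$ grows slowly enough along the ultrafilter, the same bound holds for the average over $\nu_n$. Taking $\eta=p$, we see that $\ell_0<\infty$.

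Let $\delta=1/(18d)$, and choose $\xi=F^0_\phi\eta$ which is not null, where $\phi$ vanishes beyond $\ell_0+\delta/2$. By Proposition \ref{prop-all}, all $\xi^*u_\gamma\xi$ have $0$-length at most $1/2$. Lemma \ref{lem-frames} now gives a frame $v$ with $\|(1-P^0_{1/2})(v^*u_sv)\|_2^2<\eps$ for $s\in S$. Hence $R(\theta_n)\le R_n/2$ for almost all $n$, which is a contradiction.
\end{proof}

\section{Group bases}\label{sec-bases}

\begin{definition}
A \emph{group basis} of a II$_1$ factor $(M,\tau)$ is a subgroup $\cG\subseteq\cU(M)$ which contains $\T$, generates $M$, and satisfies $\tau(v)=0$ for $v\in\cG\setminus\T$. We call it \emph{ICC} if $\Lambda=\cG/\T$ is ICC.
\end{definition}

A group basis is a twist $\nu=(\T\into\cG\onto\Lambda)$ together with an identification $M=L_\nu(\Lambda)$. The lines $\C v$ form the Fell line bundle of this twist \cite[\S6]{BE}. Sums over $v$ will run over representatives of $\cG/\T$. Let $\bar M$ be the conjugate algebra of $M$. There is a normal embedding
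\[\Delta_\cG\colon M\to M\vt\bar M\vt M,\qquad\Delta_\cG(v)=v\otimes\bar v\otimes v\quad(v\in\cG).\]
The next result is a variant of the height criterion of Ioana, Popa and Vaes \cite[\S3]{IPV}. A twisted form of that criterion is in \cite[\S4]{DV}. We include a proof, which follows the ideas of \cite{IPV}.

\begin{proposition}\label{prop-bases}
Let $\cG,\cG'$ be ICC group bases of $M$, and let $M\subseteq P$ be a unital inclusion into a tracial von Neumann algebra. If $\Delta=\Delta_\cG$ and $\Delta'=\Delta_{\cG'}$ are unitarily conjugate in $P\vt\bar P\vt P$, then $\cG$ and $\cG'$ are unitarily conjugate in $M$.
\end{proposition}
\begin{proof}
Approximate the conjugating unitary in $2$-norm by a finite sum $\Omega_0$ of elementary tensors, so that $|\langle\Omega_0\Delta'(u),\Delta(u)\Omega_0\rangle|\ge1/2$ for all $u\in\cG'$. Write $u=\sum_v\hat u(v)v$. This inner product is a finite sum of series $\sum_v\hat u(v)c_1(v)\overline{c_2(v)}c_3(v)$. Here $c_l(v)=\tau(vx_lu^*y_l)$ with fixed $x_l,y_l\in P$, so the $c_l$ are bounded in $\ell^2$ independently of $u$. Hence $\max_v|\hat u(v)|\ge c>0$ for all $u\in\cG'$, and
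\[\tau(\Delta(u)\Delta'(u)^*)=\sum_v|\hat u(v)|^4\ge c^4 .\]
So the element $\Omega$ of least $2$-norm in the closed convex hull of the $\Delta(u)\Delta'(u)^*$ is nonzero. It lies in $M\vt\bar M\vt M$ and satisfies $\Delta(x)\Omega=\Omega\Delta'(x)$. By the ICC condition, $\Delta(M)$ and $\Delta'(M)$ have trivial relative commutants in this algebra. After rescaling, $\Omega$ is therefore unitary.

The iterate $\Delta_5=(\Delta\otimes\id\otimes\id)\Delta=(\id\otimes\id\otimes\Delta)\Delta$ also has trivial relative commutant. So a unitary which intertwines $\Delta_5$ and $\Delta'_5$ is unique up to a scalar. This gives $\alpha\in\T$ with
\[(\Delta\otimes\id\otimes\id)(\Omega)\,\Omega_{123}=\alpha\,(\id\otimes\id\otimes\Delta)(\Omega)\,\Omega_{345}.\]
It also shows that exchanging the legs $1,2$ with the legs $3,4$ multiplies this unitary by a scalar.

Let $K=L^2(M)$, let $V\colon K\to K\otimes\bar K\otimes K$ be the isometry induced by $\Delta$, and put $U=\Omega^*V$. On basis vectors one checks that $(V^*\otimes1\otimes1)(1\otimes1\otimes V)=VV^*$. With the displayed identity this yields
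\begin{equation}\label{eq-Frob}
(U^*\otimes1\otimes1)(1\otimes1\otimes U)=\alpha\,UU^* .
\end{equation}
Define $L_{a,b}\in\Lb(K)$ by $L_{a,b}\zeta=U^*(a\otimes\bar b\otimes\zeta)$, and let $\mathcal L$ be the set of these operators. The symmetry under the exchange of legs gives a scalar $\alpha'$ with $LL'=\alpha'L'L$ for all $L,L'\in\mathcal L$. By \eqref{eq-Frob} we have $(L\otimes1\otimes1)U=\alpha UL$, and so $L^*L_{a,b}=\alpha L_{L^*a,b}\in\mathcal L$. Thus $\mathcal L$ contains a nonzero positive operator, which forces $\alpha'=1$. The products $L^*L'$ therefore generate a nonzero commutative $C^*$-algebra $D$.

For $a,b,c,v\in\cG$ we have $\langle L_{a,b}c,v\rangle=\langle av^*\otimes\overline{bv^*}\otimes cv^*,\Omega^*\rangle$. By Bessel's inequality $L_{a,b}$ is Hilbert--Schmidt. Since $\|L_{a,b}\|\le\|a\|_2\|b\|_2$, all of $\mathcal L$ consists of compact operators. So $D$ is spanned by mutually orthogonal minimal projections of finite rank. Left multiplication by $u\in\cG'$ conjugates $L_{a,b}$ into $L_{ua,ub}$, and right multiplication by $v\in\cG$ conjugates it into $L_{av,bv}$. We thus have commuting actions of $\cG'/\T$ and $\Lambda=\cG/\T$ on the minimal projections of $D$.

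Let $e$ be one of them. Its stabilizer $F\subseteq\Lambda$ is finite, since $e$ has finite rank. The sums over the different $\cG'$-orbits are orthogonal projections in the finite factor $M'$, and $\Lambda$ permutes them, preserving the trace. So a subgroup of finite index in $\Lambda$ preserves the $\cG'$-orbit of $e$. All points of this orbit have stabilizer $F$, so the subgroup normalizes $F$. As $\Lambda$ is ICC, $F$ is trivial.

The sum over the $\Lambda$-orbit of $e$ is now a projection in $M$ whose trace is the rank of $e$. Hence $e$ has rank one and this sum is $1$. If $w$ is a unit vector in the range of $e$, the vectors $wv$ are orthonormal, so $w$ is a unitary in $M$. There is only one $\Lambda$-orbit, so $\cG'w\subseteq w\cG$. Since both groups span $K$, we get $w^*\cG'w=\cG$.
\end{proof}

\section{Finiteness}\label{sec-finite}

In this section all $2$-norms refer to the unscaled trace $\Tr$.

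\begin{proposition}\label{prop-finite}
For every twist $\sigma$ and every $t_0>0$ there are only finitely many equivalence classes of weakly mixing $\sigma$-representations of $G$ in $N$ of dimension at most $t_0$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor-atomic} it suffices to treat irreducible representations. Fix a small $\eps>0$. By Theorem \ref{thm-loc} there is an $R$ such that each class contains a representation $\theta$ with $\|(1-P^0_R)\theta(s)\|_2\le\eps\sqrt t$ for $s\in S$, where $t=\dim\theta$.

Let $b$ be the number of $g\in H$ with $|g|_0\le R$. Let $f\in\Lb(\cH)$ be the supremum of the spectral projections $1_{\{|p(g,e)^*|>\eps/b\}}$ for these $g$. Then $f$ has rank at most $tb^3/\eps^2$, and $\|(1-f)P^0_R(p)\|\le\eps$. From
\[(1-f)p=(1-f)P^0_R(p)\,p+(1-f)(p-P^0_R(p))\,p\]
we get $\|(1-f)p\|_2\le2\eps\sqrt t$. In particular $f\ne0$, so $t\ge\eps^2/b^3$. Moreover,
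\[\|\theta(s)-fP^0_R(\theta(s))f\|_2\le5\eps\sqrt t\qquad(s\in S).\]
After conjugating with a unitary in $\Lb(\cH)$, the projection $f$ lies under a fixed projection of finite rank. The approximating elements then lie in a fixed compact set.

If there were infinitely many classes, we would thus find inequivalent $\theta,\theta'$ with $\|\theta(s)-\theta'(s)\|_2\le12\eps\sqrt t$ for $s\in S$. The vector $\zeta=pp'$ then satisfies $\|\zeta\|_2\ge(1-12\eps)\sqrt t$ and $\|\theta(s)\zeta-\zeta\theta'(s)\|_2\le12\eps\sqrt t$. For small $\eps$, \eqref{eq-gap} gives a nonzero intertwiner in $pL^2(N)p'$. By irreducibility its polar part is an equivalence, which is a contradiction.
\end{proof}

We can now prove the main result. By an \emph{embedding into an amplification} of $L_\omega(H)$ we mean a normal unital $*$-homomorphism into some $pNp$ with $0<\Tr(p)<\infty$.

\begin{theorem}\label{thm-main}
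Let $G$ be an ICC group with property (T), let $\sigma$ be a twist over $G$, and put $M=L_\sigma(G)$. Suppose that $M$ embeds into an amplification of $L_\omega(H)$, for some twist $\omega$ over a finite product $H$ of hyperbolic groups. Let $t_0>0$. Then $M^t$ has an ICC group basis for only finitely many $t\in(0,t_0]$, and each $M^t$ has only finitely many ICC group bases up to unitary conjugacy.
\end{theorem}
\begin{proof}
Choose an embedding $\Phi\colon M\to pNp$ for which the number $d$ of factors of $H$ is minimal. Then $d\ge1$, since $M$ is a II$_1$ factor. Amplifying $\Phi$, we regard $M^t$ as a subalgebra of $P=p_tNp_t$, where $\Tr(p_t)=t\Tr(p)$. No nonzero projection of finite trace in $p_tB_ip_t$ commutes with $M^t$. Otherwise, by \eqref{eq-Bi}, the factor $M^t$ and hence $M$ would embed into an amplification of $L_\omega(\widehat H_i)$. In particular all $H_i$ are infinite.

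The algebra $P\vt\bar P\vt P$ is a corner of $N\vt\bar N\vt N$, which is the algebra of \S\ref{sec-prel} for the group $H^3$ and the twist $\omega\times\bar\omega\times\omega$. The algebras of kernels for the $3d$ factors of $H^3$ arise by replacing one leg by $B_i$ or $\bar B_i$. Let $\cG$ be a group basis of $M^t$. Suppose that a nonzero projection of finite trace in one of these algebras lies under $p_t\otimes\bar p_t\otimes p_t$ and commutes with $v\otimes\bar v\otimes v$ for all $v\in\cG$. Applying the trace to the other two legs gives a nonzero positive integrable element of $p_tB_ip_t$, or of its conjugate, which commutes with $\cG$. We have just excluded this.

Now amplify $\Delta_\cG\colon M^t\to P\vt\bar P\vt P$ by $1/t$ and restrict it to the canonical unitaries of $M$. Amplification preserves relative commutants and only rescales their traces. So we obtain a weakly mixing $\sigma$-representation $\theta_\cG$ of $G$ in $N\vt\bar N\vt N$, of dimension $t^2\Tr(p)^3$. By Proposition \ref{prop-finite} these representations fall into finitely many equivalence classes for $t\le t_0$.

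Suppose that $\theta_\cG$ and $\theta_{\cG'}$ are equivalent. Comparing dimensions, we see that $\cG$ and $\cG'$ are bases of the same $M^t$. Amplifying back, we see that $\Delta_\cG$ and $\Delta_{\cG'}$ are unitarily conjugate in $P\vt\bar P\vt P$. If both bases are ICC, they are unitarily conjugate in $M^t$ by Proposition \ref{prop-bases}.
\end{proof}

We say that twists over two groups are isomorphic if there is an isomorphism of the extension groups which is the identity on $\T$.

\begin{corollary}\label{cor-sub}
Let $G$ be an ICC subgroup with property (T) of a finite product $H$ of hyperbolic groups. Let $\sigma$ be the restriction of a twist over $H$, and let $M=L_\sigma(G)$.
\begin{enumerate}
\item Up to isomorphism there are only finitely many twists $\nu$ over ICC groups $\Lambda$ with $L_\nu(\Lambda)\cong M$. In particular, there are only finitely many groups $\Lambda$ with $L(\Lambda)\cong L(G)$.
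\item The fundamental group of $M$ is trivial.
\item The automorphisms of the twist $\sigma$ form a subgroup of finite index in $\Out(M)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is the case $t=1$ of the theorem, together with the fact that $L(\Lambda)$ is a II$_1$ factor only if $\Lambda$ is ICC. If $M^t\cong M$ for some $t<1$, then all $M^{t^n}$ have ICC group bases. This contradicts the theorem and proves (2). The subgroup in (3) is the stabilizer of the class of $G_\sigma$ for the action of $\Out(M)$ on the finite set of conjugacy classes of ICC group bases.
\end{proof}

\begin{corollary}\label{cor-def}
Let $G$ be a nonempty finite product of ICC hyperbolic groups with property (T), and let $\sigma$ be any twist over $G$. Up to isomorphism there are only finitely many twists $\nu$ over ICC groups $\Lambda$ with $C_r^*(\Lambda,\nu)\cong C_r^*(G,\sigma)$. Moreover, the maps which send $[\sigma]\in H^2(G,\T)$ to the isomorphism classes of $C_r^*(G,\sigma)$ and of $L_\sigma(G)$ are finite-to-one.
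\end{corollary}
\begin{proof}
The group $G$ has trivial amenable radical, so $C_r^*(G,\sigma)$ has a unique tracial state \cite{BK}. An isomorphism of the $C^*$-algebras therefore extends to the von Neumann algebras, and Corollary \ref{cor-sub}(1) applies. For the last claim it remains to see that $\Out(G)$ is finite. The factors of $G$ are centreless and directly indecomposable, so automorphisms permute them. Each factor has finite outer automorphism group by Paulin's theorem \cite{Pau}.
\end{proof}

\begin{remark}
Let $G$ be an ICC hyperbolic group with property (T). By \cite[Theorem 8.1]{BE} and \cite{Laf}, the algebras $C_r^*(G,\sigma)$ have the same $K$-groups as $[\sigma]$ runs through a connected component of $H^2(G,\T)$. By Corollary \ref{cor-def}, each isomorphism class nevertheless occurs only finitely often in this family. Our proof is by contradiction, and it gives no explicit bound for the number of group bases.
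\end{remark}

\end{document}
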